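\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{rem}[defi]{Remark}
\newtheorem{ex}[defi]{Example}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Kh}{\widehat K}
\newcommand{\p}{\mathfrak p}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\pf}{\noindent\textit{Proof}: }

\title[Key polynomials, embedded discs and plane fibrations]{Key polynomials, embedded discs and local triviality of plane fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{affine fibrations, valuation rings, key polynomials, Tate algebras}
\subjclass{14R25, 14R10, 13A18, 14G22}

\begin{document}
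\begin{abstract}
We prove that a separated flat family of affine planes over a valuation ring containing $\Q$ is trivial, whatever the valuation and without supposing the family affine. It follows that such a family over an integral noetherian $\Q$-scheme becomes Zariski locally trivial after a blowing up: in relative dimension $2$ and characteristic zero, the Dolgachev--Weisfeiler conjecture holds up to a modification of the base.
\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Dolgachev and Weisfeiler conjectured in \cite{VD} that a flat affine family of affine $n$-spaces over a normal noetherian base is Zariski locally trivial. The case $n=1$ was proved in \cite{KM}. For $n=3$ the conjecture is false, already over the complex affine line (see \cite{OA} and \cite{ADWW}). For $n=2$, A.~Sathaye proved it in \cite{Sa} over a discrete valuation ring containing $\Q$, and T.~Asanuma showed in \cite{As} that the hypothesis on the characteristic is needed. Sathaye's theorem was complemented in \cite{AB} for noetherian domains of dimension $1$, and in \cite{GG} by a descent criterion over discrete valuation rings of any characteristic.

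These results on planes suppose that the base is noetherian of dimension $1$ and that the total space is affine. Families which are not supposed affine are studied by A.~Dubouloz, K.~K.~Madhavan Vijayalakshmi and P.~A.~{\O}stv{\ae}r in \cite{DMO}. Over a Dedekind base, local triviality is obtained there under the condition of affineness. Over a smooth surface it can fail, as an example going back to J.~Winkelmann \cite{Wi} shows.

We settle here the problem for families of planes over all valuation rings. If $V$ is a valuation ring which is not a field, the separated flat families of planes over $V$ are all trivial if and only if $V$ contains $\Q$ (Theorem \ref{thmval}). We deduce that a separated flat family of planes over an integral noetherian $\Q$-scheme of any dimension becomes Zariski locally trivial after a blowing up, centered in the locus where it is not already so (Theorem \ref{thmblow}). To our knowledge both statements are new for affine families, and the first one is new for discrete valuation rings when affineness is not assumed. In this generality the blowing up cannot be omitted. We make no claim on the original form of the conjecture, which asks that it can be omitted for an affine family over a normal base.

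The general plan, which is to improve a coordinate system of the generic fibre by means of a theorem of Abhyankar--Moh type, is that of Sathaye. His induction counts powers of a uniformizer, and no such integer exists when the value group is dense. We work in the completion along the closed fibre. There an infinite sequence of corrections of one coordinate can be made in a single step, and the induction bears only on an effective degree. Moreover, all we need to know about the coordinates is that they embed a closed bidisc in the plane, and this follows from separatedness.

The first section contains the definitions and the results that we quote. In the second section we study a closed disc embedded in the plane. We construct a finite sequence of key polynomials for a valuation of rank $2$, and we deduce a divisibility relation between the effective degrees of the two coordinates. In the third section we show that, in residue characteristic zero, every embedded closed bidisc is straightened by a polynomial automorphism. The fourth section deals with valuation rings and Pr\"ufer domains, and the last one with a base of arbitrary dimension.

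\medskip
\noindent\textbf{Notation.} All rings are commutative. In the first three sections, $(K,\nu)$ is a field with a valuation of rank $1$, of valuation ring $V$, maximal ideal $\mathfrak m$, residue field $k$ and value group $\Gamma\subset\mathbb R$. Its completion is $\Kh$. The residue field of a point $s$ of a scheme is $\kappa(s)$. If $X$ is an $S$-scheme, $X_{S'}$ (resp. $X_R$) is its base change to an $S$-scheme $S'$ (resp. $\Spec R$). The ring of global functions of $X$ is $\OO(X)$.

\section{Plane fibrations, Tate algebras and effective degree}

\begin{defi}
A \textbf{plane fibration} over a scheme $S$ is a separated flat morphism of finite presentation $X\to S$ such that $X_{\kappa(s)}\simeq\A^2_{\kappa(s)}$ for all $s\in S$. It is \textbf{trivial} if $X\simeq\A^2_S$ over $S$, and \textbf{locally trivial} if it is trivial over the members of a Zariski open covering of $S$.
\end{defi}

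We will use the following results.

\begin{prop}\label{fibrewise}\textup{(\cite{EGA}, 17.9.5)}
Let $\varphi:X\to X'$ be a morphism of $S$-schemes of finite presentation, with $X$ flat over $S$. If $\varphi$ is an isomorphism on all fibres, it is an isomorphism.
\end{prop}

\begin{thm}\label{bhatt}\textup{(\cite{Bh}, Theorem 1.1)}
Let $X$ be a quasi-compact and quasi-separated scheme, $B$ a ring and $I$ an ideal such that $B=\varprojlim B/I^n$. Then $X(B)=\varprojlim X(B/I^n)$.
\end{thm}

\begin{thm}\label{plane}
Let $\kappa$ be a field.
\begin{enumerate}
\item \textup{(\cite{vdK})} The group of automorphisms of $\A^2_\kappa$ is generated by the affine automorphisms and the maps $(x,y)\mapsto(x,y+P(x))$.
\item \textup{(\cite{Ka})} If $\kappa$ has characteristic zero, a $\kappa$-scheme which becomes an affine plane over an extension of $\kappa$ is isomorphic to $\A^2_\kappa$.
\end{enumerate}
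\end{thm}

\begin{rem}\label{openimm}
\textup{An open immersion $\A^2_\kappa\to\A^2_\kappa$ is an isomorphism. Indeed, the complement of its image is empty or a curve, and the equation of such a curve would give a non-constant unit on $\A^2_\kappa$.}
\end{rem}

Write $T_1=\Kh\langle u\rangle$ and $T_2=\Kh\langle u,v\rangle$ for the Tate algebras, made of the power series whose coefficients tend to $0$. We extend $\nu$ to $T_n$ by taking the minimum of the values of the coefficients, and we put $T_n^\circ=\{h\in T_n\mid\nu(h)\geqslant0\}$. The reduction of $h\in T_n^\circ$ is a polynomial $\overline h$ with coefficients in $k$. Recall that the residue fields of the maximal ideals of $T_n$ are finite over $\Kh$, and that every $\Kh$-homomorphism from $T_n$ to a finite dimensional $\Kh$-algebra is continuous (\cite{BGR}, 6.1.2 and 6.1.3).

\begin{defi}
Let $h\in T_n\setminus\{0\}$, and choose $c\in K$ such that $\nu(c)=\nu(h)$. The \textbf{effective degree} $\delta(h)$ is the total degree of the reduction of $h/c$.
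\end{defi}

We have $\delta(gh)=\delta(g)+\delta(h)$. In particular, a unit of $T_n$ has effective degree $0$.

\begin{lem}\label{basis}
Let $x\in T_1$ with $\nu(x)=0$ and $\delta(x)=N\geqslant1$. Every $h\in T_1$ has a unique expression
\[h=\sum_{j=0}^{N-1}r_j(x)u^j,\]
where the $r_j$ are Tate series in one variable. Moreover $\nu(h)=\min_j\nu(r_j)$, and $\delta(r(x))=N\delta(r)$ for every Tate series $r\neq0$.
\end{lem}
\pf The polynomials $\overline x^iu^j$, for $i\geqslant0$ and $0\leqslant j<N$, have distinct degrees. This gives the uniqueness and the two formulas. For the existence, write $x=P+\pi z$ with $\pi\in\mathfrak m\setminus\{0\}$, $z\in T_1^\circ$, and $P\in V[u]$ of degree $N$ with invertible leading coefficient. The $P^iu^j$ form a basis of $V[u]$, so the $x^iu^j$ generate the $V$-module $T_1^\circ/\pi T_1^\circ$. We conclude by successive approximations modulo the powers of $\pi$.\qed

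\begin{defi}
A pair $(x,y)$ of elements of $T_n$ is an \textbf{embedding} if two $\Kh$-homomorphisms from $T_n$ to a finite dimensional $\Kh$-algebra are equal as soon as they agree on $x$ and on $y$.
\end{defi}

\begin{rem}\label{remembed}
\textup{The components of a rigid analytic open immersion of the closed bidisc in the plane form an embedding. The image of an embedding under a polynomial automorphism of the plane is an embedding. If $(x,y)$ is an embedding in $T_2$, then $(x(u,0),y(u,0))$ is an embedding in $T_1$.}
\end{rem}

\begin{lem}\label{jac}
The Jacobian determinant $J(x,y)$ of an embedding $(x,y)$ in $T_2$ is a unit of $T_2$.
\end{lem}
\pf Otherwise it is killed by a homomorphism $\alpha$ from $T_2$ to a finite extension $K'$ of $\Kh$. Take a non-zero vector $(\lambda_1,\lambda_2)$ in the kernel of the image under $\alpha$ of the Jacobian matrix. Then
\[h\longmapsto\alpha(h)+\varepsilon\left(\lambda_1\alpha(\partial_uh)+\lambda_2\alpha(\partial_vh)\right)\]
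is a homomorphism to $K'[\varepsilon]/(\varepsilon^2)$. It differs from $\alpha$ and agrees with it on $x$ and $y$, which is a contradiction.\qed

\section{Key polynomials and embedded discs}

Throughout this section $(x,y)$ is an embedding in $T_1$ such that $y\neq0$, $\nu(x)=0$ and $N=\delta(x)$ is invertible in $k$. Write $R=\Kh\langle x\rangle\subset T_1$. By Lemma \ref{basis}, $T_1$ is a free $R$-module with basis $1,u,\dots,u^{N-1}$.

\begin{lem}\label{monogenic}
We have $T_1=R[y]$.
\end{lem}
\pf Consider $T_1$ as a finite module over the polynomial ring $R[Y]$, with $Y$ acting as $y$. By Nakayama's lemma, it is enough to show that $K'=R[Y]/\mathfrak n$ maps onto $B=T_1/\mathfrak nT_1$ for every maximal ideal $\mathfrak n$ of $R[Y]$. Suppose that $B\neq0$. Then $K'$ embeds in the residue field of a maximal ideal of $T_1$, so $K'$ and $B$ are finite over $\Kh$. The two natural maps $T_1\to B\otimes_{K'}B$ agree on $x$ and $y$, hence they are equal. Thus $b\otimes1=1\otimes b$ for all $b\in B$, which forces $\dim_{K'}B=1$.\qed

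\medskip
Put $L=\Frac(R)$ and $E=\Frac(T_1)=L(y)$, so that $[E:L]=N$. The minimal polynomial $F$ of $y$ over $L$ is its characteristic polynomial on $T_1$, hence $F\in R[Y]$. The formula
\[\mu(h)=(\nu(h),-\delta(h))\in(\Gamma\times\Z)_{lex}\]
defines a valuation of $T_1$. We extend $\mu$ and $\delta$ to $E^*$. We have $\delta(L^*)=N\Z$, and $\delta$ is non-negative on $R\setminus\{0\}$. We call \textit{class} of $h\in E^*$ the image of $\delta(h)$ in $\Z/N\Z$. Elements of distinct classes have distinct values. So they are linearly independent over $L$, and the value of a linear combination of them is the least value of its terms. For $Q\in L[Y]$ we write $\mu(Q)$ and $\delta(Q)$ instead of $\mu(Q(y))$ and $\delta(Q(y))$.

\begin{lem}\label{classes}
The non-zero elements of an $L$-subspace $W$ of $E$ lie in exactly $\dim_LW$ classes.
\end{lem}
\pf Let $\Lambda$ be the set of these classes. By linear independence, $\sharp\Lambda\leqslant\dim W$. The subspace generated by the $u^j$, with $0\leqslant j<N$ and $j\notin\Lambda$, has dimension $N-\sharp\Lambda$ and meets $W$ only in $0$. This gives the opposite inequality.\qed

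\medskip
The next lemma constructs key polynomials for $\mu$, as in \cite{ML}. The extension $E\vert L$ is defectless and no limit step occurs. For the general relation between the defect and limit key polynomials, see \cite{Va} and \cite{SS}; our case can be treated directly.

\begin{lem}\label{keypol}
Suppose that $N$ does not divide $\delta(y)$. There exist integers $N=e_0>e_1>\dots>e_s=1$ and monic polynomials $Q_1=Y,Q_2,\dots,Q_s\in L[Y]$ such that, writing $\delta_i=\delta(Q_i)$:
\[\deg Q_i=N/e_{i-1},\qquad e_i=\gcd(e_{i-1},\delta_i).\]
Moreover, for $0\leqslant i\leqslant s$:
\begin{equation}\label{small}
h\in L[Y]\setminus\{0\},\ \deg h<N/e_i\ \Longrightarrow\ \delta(h)\in e_i\Z.
\end{equation}
\end{lem}
\pf For $i=0$, \eqref{small} is clear, and the hypothesis allows us to take $Q_1=Y$. Suppose that $Q_1,\dots,Q_i$ are constructed. Put $n_j=e_{j-1}/e_j$; this is the order of $\delta_j$ modulo $e_{j-1}$. The monomials
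\begin{equation}\label{monomials}
Q_1^{a_1}\cdots Q_i^{a_i},\qquad0\leqslant a_j<n_j,
\end{equation}
are monic, and there is one of each degree smaller than $N/e_i$. Their classes are distinct and fill $e_i\Z/N\Z$. This proves \eqref{small} for $i$.

If $e_i=1$, we stop. Otherwise $N/e_i<N$, and the polynomials in $y$ of degree at most $N/e_i$ form a subspace of $E$ of dimension $N/e_i+1$. By Lemma \ref{classes}, one of them has its effective degree outside $e_i\Z$. By \eqref{small}, its degree is $N/e_i$. We divide it by its leading coefficient to obtain $Q_{i+1}$.\qed

\medskip
We now remove the denominators, using the approximate roots and the Tschirnhausen transformation of Abhyankar and Moh \cite{AM1}.

\begin{prop}\label{integral}
In the situation of Lemma \ref{keypol}, each $Q_i$ can be replaced by a monic polynomial of $R[Y]$ having the same degree and the same value under $\mu$.
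\end{prop}
\pf Put $Q_{s+1}=F$. We proceed by descending induction on $i$, so we suppose that $Q_{i+1}\in R[Y]$. Write $Q=Q_i$, $m=\deg Q$, $n=e_{i-1}/e_i\geqslant2$ and
\[Q_{i+1}=Q^n+c,\qquad c=c_1Q^{n-1}+\dots+c_n,\qquad\deg c_j<m.\]

We claim that $\mu(c)=n\mu(Q)$. If $i=s$, this follows from $F(y)=0$. If $i<s$ and the claim fails, then $\delta_{i+1}$ equals $n\delta_i$ or $\delta(c)$. By \eqref{small} it belongs to $e_i\Z$, which contradicts $e_{i+1}<e_i$.

By \eqref{small} again, a non-zero term $c_jQ^{n-j}$ has effective degree congruent to $(n-j)\delta_i$ modulo $e_{i-1}$. These residues are distinct for $1\leqslant j\leqslant n$. So $\mu(c)$ is the least value of these terms, and $\mu(c_1)\geqslant\mu(Q)$. Equality is impossible, since $\delta(c_1)\in e_{i-1}\Z$ when $c_1\neq0$, whereas $\delta_i\notin e_{i-1}\Z$.

Suppose that $c_1\neq0$ and put $\widetilde Q=Q+c_1/n$. As $n$ divides $N$, it is a unit of $V$. Hence $\widetilde Q$ is monic of degree $m$ and $\mu(\widetilde Q)=\mu(Q)$. The polynomial
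\[Q_{i+1}-\widetilde Q^n=\sum_{j=2}^n\left(c_j-\binom nj\frac{c_1^j}{n^j}\right)Q^{n-j}\]
has degree smaller than $(n-1)m+\deg c_1$. Therefore, when $Q$ is replaced by $\widetilde Q$, the coefficient $c_1$ becomes zero or its degree decreases. After finitely many replacements we have $c_1=0$, that is $\deg(Q_{i+1}-Q^n)<(n-1)m$.

Write then $Q=Y^m+q_1Y^{m-1}+\dots+q_m$. For $1\leqslant j\leqslant m$, the coefficient of $Y^{nm-j}$ in $Q_{i+1}$ is the sum of $nq_j$ and of a polynomial in $q_1,\dots,q_{j-1}$ with integer coefficients. By induction on $j$, all the $q_j$ belong to $R$.\qed

\medskip
The following statement is the analogue for the closed disc of the epimorphism theorem of \cite{AM2}. It plays the part of the generalized epimorphism theorem used in \cite{Sa}.

\begin{thm}\label{disc}
The integer $\delta(y)$ is a multiple or a divisor of $N$.
\end{thm}
\pf Suppose that it is not a multiple of $N$, and take $Q_1,\dots,Q_s\in R[Y]$ as in Proposition \ref{integral}; we still have $\delta_1=\delta(y)>0$. The monomials \eqref{monomials}, for $i=s$, are monic polynomials of $R[Y]$ of degrees $0,\dots,N-1$. By Lemma \ref{monogenic}, their values at $y$ form a basis of $T_1$ over $R$, and their classes are distinct.

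Let $j$ be the remainder of $(n_1-1)\delta_1$ modulo $N$, and expand $u^j$ in this basis. The term of least value has the class of $u^j$, so it is of the form $rQ_1(y)^{n_1-1}$ with $r\in R$. Hence
\[(n_1-1)\delta_1\leqslant\delta(r)+(n_1-1)\delta_1=j<N=n_1e_1.\]
Since $n_1\geqslant2$, we get $\delta_1<2e_1$. But $\delta_1$ is a positive multiple of $e_1$. So $\delta_1=e_1$, which divides $N$.\qed

\section{Embedded bidiscs and polynomial automorphisms}

We say that two pairs of elements of $T_2$ are \textit{equivalent} if one is the image of the other under an automorphism of $\A^2_K$. Note that the coefficients are taken in $K$, not only in $\Kh$.

In this section $k$ is infinite. Given finitely many non-zero elements $h$ of $T_2$, we can then make a linear change of $u,v$, with matrix in $GL_2(V)$, after which $h(u,0)$ has the same value and the same effective degree as $h$. It suffices that the forms of highest degree of the normalized reductions do not vanish at $(1,0)$.

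\begin{lem}\label{best}
Let $(x,y)$ be an embedding in $T_2$ with $\nu(x)=0$ and $N=\delta(x)\geqslant1$. There exist a polynomial $P$ with coefficients in $K$ and $c\in K^*$ such that $(y-P(x))/c$ has value $0$ and its reduction is not in $k[\overline x]$.
\end{lem}
\pf We may suppose that $x_0=x(u,0)$ has value $0$ and effective degree $N$. For $h\in T_2$, expand $h(u,0)=\sum_{j<N}r_j(x_0)u^j$ as in Lemma \ref{basis}, and put $\rho(h)=r_0(x)$. Then $\rho$ is a $\Kh$-linear projection of $T_2$ onto $\Kh\langle x\rangle$, and $\nu(\rho(h))\geqslant\nu(h)$.

By Lemma \ref{jac} we have $J(x,y)\neq0$, so $y\neq\rho(y)$. Choose $c\in K^*$ such that $z=(y-\rho(y))/c$ has value $0$; note that $\rho(z)=0$. If $\overline z\in k[\overline x]$, there is $r\in V[x]$ such that $\nu(r-z)>0$ and $\nu(r)=0$. This is impossible because $r=\rho(r-z)$. It remains to choose $P$, with coefficients in $K$, such that $\nu(\rho(y)-P(x))>\nu(c)$.\qed

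\begin{prop}\label{straight}
Let $(x,y)$ be an embedding in $T_2$. Suppose that $k$ has characteristic zero or that $\delta(x)$ is invertible in $k$. Then $(x,y)$ is equivalent to a pair of elements of $T_2^\circ$ whose reductions are algebraically independent over $k$.
\end{prop}
\pf By Lemma \ref{jac}, $x\notin\Kh$. In characteristic zero, we subtract from $x$ an element of $K$ close enough to $x(0,0)$, and we obtain $\delta(x)\geqslant1$. So in both cases the equivalence class contains a pair such that $N=\delta(x)$ is invertible in $k$. Choose such a pair with $N$ minimal, and multiply $x$ by a constant so that $\nu(x)=0$.

By Lemma \ref{best}, we can suppose that $\nu(y)=0$ and $\overline y\notin k[\overline x]$. Subtracting from $y$ an element of $V[x]$, we can also suppose that $M=\deg\overline y$ is the least degree of an element of $\overline y+k[\overline x]$. In particular $M\geqslant1$.

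Suppose that $N$ does not divide $M$. After a linear change of $u,v$, the embedding $(x(u,0),y(u,0))$ consists of elements of value $0$ and of effective degrees $N$ and $M$. By Theorem \ref{disc}, $M$ is a proper divisor of $N$. It is then invertible in $k$, and the pair $(y,x)$ contradicts the minimality of $N$.

Thus $M=qN$ for an integer $q$. Let $x^+$ and $y^+$ be the forms of highest degree of $\overline x$ and $\overline y$. Suppose that $\overline x$ and $\overline y$ satisfy a non-trivial polynomial relation. Its part of highest weight, for the weights $N$ and $M$, shows that $y^+/(x^+)^q$ is algebraic over $k$. As $k$ is algebraically closed in $k(u,v)$, this quotient is a constant $\lambda\in k$. Then $\overline y-\lambda\overline x^q$ has degree smaller than $M$, which is a contradiction.\qed

\begin{coro}\label{bidisc}
Suppose that $k$ has characteristic zero. Every embedding $(x,y)$ in $T_2$ is equivalent to the image of $(u,v)$ under an automorphism of $T_2$. In particular, $K[x,y]$ is dense in $T_2$.
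\end{coro}
\pf Take $(x,y)$ as in the conclusion of Proposition \ref{straight}. In characteristic zero, the Jacobian of $(\overline x,\overline y)$ is not zero. It is the reduction of the unit $J(x,y)$, so it is constant, and $(\overline x,\overline y)$ is an \'etale endomorphism of $\A^2_k$.

Suppose that it takes the same value at two points $\overline a$ and $\overline b$, defined over a finite extension of $k$. Lift $\overline a$ to a point $a$ of the bidisc over the corresponding unramified extension of $\Kh$. By Hensel's lemma, $\overline b$ has a lift $b$ at which $(x,y)$ takes the same value as at $a$. Hence $a=b$ and $\overline a=\overline b$.

Our endomorphism is therefore an open immersion, and it is an automorphism by Remark \ref{openimm}. An endomorphism of $T_2$ whose reduction is bijective is itself bijective (\cite{BGR}, 5.1.3).\qed

\begin{rem}
\textup{Thus, in residue characteristic zero, every closed bidisc embedded in the plane is a Runge domain. The corresponding statement over $\mathbb C$ is false, by an example of J.~Wermer \cite{We}.}
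\end{rem}

\section{Plane fibrations over valuation rings}

\begin{thm}\label{rankone}
Let $X$ be a plane fibration over a valuation ring $V$ of rank $1$, with quotient field $K$ and residue field $k$. Write $X_K=\Spec K[x,y]$ and $X_k=\Spec k[u,v]$. Then $X$ is trivial in each of the following cases:
\begin{enumerate}
\item $k$ has characteristic zero;
\item $k$ is infinite, $x\in\OO(X)$, and the restriction of $x$ to $X_k$ is a non-constant polynomial whose degree is invertible in $k$.
\end{enumerate}
\end{thm}
\pf Fix $\pi\in\mathfrak m\setminus\{0\}$ and write $V_n=V/\pi^nV$, $X_n=X_{V_n}$. As $V$ has rank $1$, $\Spec V_n$ has a single point, and $X_n$ is a thickening of $X_k$. It is therefore affine (\cite{St}, Tag 06AD). Lift $u,v$ successively to all the $X_n$. By Proposition \ref{fibrewise}, we obtain compatible isomorphisms
\[X_n\simeq\Spec V_n[u,v]=\Spec(T_2^\circ/\pi^nT_2^\circ).\]
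By Theorem \ref{bhatt}, they come from a $V$-morphism $\psi:\Spec T_2^\circ\to X$. It induces a homomorphism $\psi^*:K[x,y]\to T_2$.

We first check that
\begin{equation}\label{functions}
\OO(X)=\{h\in K[x,y]\mid\psi^*h\in T_2^\circ\}.
\end{equation}
Since $X$ is flat, quasi-compact and separated, $\OO(X)\subset\OO(X)[1/\pi]=K[x,y]$. Let $h=a/\pi^n$ with $a\in\OO(X)$, and suppose that $\psi^*h\in T_2^\circ$. Then $a$ vanishes on $X_n$, so it is a section of $\pi^n\OO_X$. By flatness, $h\in\OO(X)$. The other inclusion is clear.

Next we show that $(\psi^*x,\psi^*y)$ is an embedding. Let $\alpha,\beta$ be two homomorphisms from $T_2$ to a finite dimensional $\Kh$-algebra $C$ which agree on $\psi^*x$ and $\psi^*y$. Let $C_0$ be the subring of $C$ generated by $\alpha(T_2^\circ)$ and $\beta(T_2^\circ)$. By continuity it is bounded, so $\bigcap_n\pi^nC_0=0$. Composing with $\psi$, we get two morphisms $\Spec C_0\to X$. They agree on $\Spec C_0[1/\pi]$, which is schematically dense. As $X$ is separated, they are equal. Reducing modulo $\pi^n$, we find that $\alpha(u)-\beta(u)$ and $\alpha(v)-\beta(v)$ belong to $\pi^nC_0$, for all $n$. These differences are thus zero, and $\alpha=\beta$.

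We can now apply Proposition \ref{straight}. By \eqref{functions}, after a change of the coordinates $x,y$ of $X_K$, we have $x,y\in\OO(X)$ and their restrictions $\overline x,\overline y$ to $X_k$ are algebraically independent. Consider the morphism $\varphi=(x,y):X\to\A^2_V$. It is an isomorphism on the generic fibre.

Let $\Spec B$ be an affine open subset of $X$ meeting $X_k$. Then $B\subset K(x,y)$, and $B/\mathfrak mB$ is a domain with quotient field $k(u,v)$. Any $b\in B$ can be written as $P(x,y)/Q(x,y)$, where the coefficients of $P$ and $Q$ are in $V$ and not all in $\mathfrak m$. We have
\[\overline Q(\overline x,\overline y)\,\overline b=\overline P(\overline x,\overline y).\]
By algebraic independence, $\overline P(\overline x,\overline y)$ and $\overline Q(\overline x,\overline y)$ are not both zero. So the second one is not zero, and $\overline b\in k(\overline x,\overline y)$. This shows that $\varphi_k$ is birational.

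In particular the Jacobian of $\varphi_k$ is not zero. By Lemma \ref{jac} it is the reduction of a unit of $T_2$, so it is constant. Thus $\varphi_k$ is \'etale and birational. It is an open immersion by Zariski's main theorem, and an isomorphism by Remark \ref{openimm}. We conclude by Proposition \ref{fibrewise}.\qed

\medskip
The next lemma is used for composite valuations, and again in the last section.

\begin{lem}\label{glue}
Let $R$ be a domain and $\p$ a prime ideal such that $\p R_\p=\p$. A plane fibration $X$ over $R$ which is trivial over $R_\p$ and over $R/\p$ is trivial.
\end{lem}
\pf Write $\kappa=\kappa(\p)$. The hypothesis gives an exact sequence
\[0\longrightarrow R\longrightarrow R_\p\oplus R/\p\longrightarrow\kappa\longrightarrow0.\]
Tensoring it with the flat sheaf $\OO_X$ and taking global sections, we get
\[\OO(X)=\OO(X_{R_\p})\times_{\OO(X_\kappa)}\OO(X_{R/\p}).\]
Choose coordinate systems of $X_{R_\p}$ and of $X_{R/\p}$. Their restrictions to $X_\kappa$ differ by an automorphism of $\A^2_\kappa$. This automorphism lifts to the local ring $R_\p$, because the generators of Theorem \ref{plane}(1) do. So we can suppose that the two restrictions are equal, and we obtain a morphism $\varphi:X\to\A^2_R$ which is an isomorphism over $R_\p$ and over $R/\p$.

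For $h\in R\setminus\p$ we have $\p=h\p\subset hR$. Hence every prime ideal of $R$ contains $\p$ or is contained in it, and $\varphi$ is an isomorphism on all fibres. Apply Proposition \ref{fibrewise}.\qed

\begin{thm}\label{thmval}
Let $V$ be a valuation ring which is not a field. The following assertions are equivalent:
\begin{enumerate}
\item $V$ contains $\Q$;
\item every plane fibration over $V$ is trivial;
\item every affine plane fibration over $V$ is trivial.
\end{enumerate}
\end{thm}
\pf Suppose (1), and let $X$ be a plane fibration over $V$. If $V$ has finite rank, we use induction on the rank. Rank $1$ is Theorem \ref{rankone}. In higher rank, let $\p$ be the prime ideal of height $1$. Then $V_\p$ and $V/\p$ are valuation rings of smaller rank containing $\Q$, and $\p V_\p=\p$, so Lemma \ref{glue} applies.

In general, $V$ is the filtered union of the valuation rings $V_0=V\cap K_0$, where $K_0$ runs over the finitely generated subfields of $\Frac(V)$. These rings have finite rank. By \cite{EGA}, 8.8.2, $X$ comes from a scheme $X_0$ of finite presentation over some $V_0$. The map $V_0\to V$ is faithfully flat. So $X_0$ is flat and separated, and each of its fibres becomes an affine plane over a field extension. By Theorem \ref{plane}(2), $X_0$ is a plane fibration. It is therefore trivial, and so is $X$. This proves (2), which implies (3).

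Suppose now that the residue characteristic of $V$ is $p>0$. We use Asanuma's example (\cite{As}, Theorem 5.1). Take $\pi=p$ if $p\neq0$ in $V$, and any non-zero element $\pi$ of the maximal ideal otherwise. Put
\[f=x^{p^2}-y-y^{p(p+1)},\qquad A=V[x,y,z]/(\pi z-f).\]
The algebra $A$ is flat, since its equation has an invertible coefficient. Over a field $\kappa$ of characteristic $p$, the substitution $x=t+t^{p(p+1)}$, $y=t^{p^2}$ identifies $\kappa[x,y]/(f)$ with $\kappa[t]$: both rings are free of rank $p^2$ over $\kappa[y]$, and $t=x-(x^p-y^{p+1})^{p+1}$. So all the fibres of $\Spec A$ are planes.

If $A$ were a polynomial ring, the same would hold over a finitely generated subring of $V$ containing $\pi$. The localization of this subring at the center of $V$ is dominated by a discrete valuation ring $W$. Over $W$, the functions $x,y$ would be elements of a polynomial ring $W[u,v]$ which are coordinates of the generic fibre. Their reductions would be non-constant, with degrees in the ratio $(p+1):p$. But for such a pair over a discrete valuation ring, one of the two degrees divides the other (\cite{As}, Corollary 4.9; \cite{BD}, Theorem 2.7). Hence (3) fails.\qed

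\begin{coro}\label{prufer}
Let $R$ be a Pr\"ufer domain containing $\Q$. Every plane fibration over $R$ is the spectrum of the symmetric algebra of a projective $R$-module of rank $2$. If $R$ is a B\'ezout domain, it is trivial.
\end{coro}
\pf The local rings of $R$ are valuation rings. By Theorem \ref{thmval} and finite presentation, the fibration is locally trivial, and in particular affine. By \cite{BCW}, a finitely presented algebra which is locally polynomial is the symmetric algebra of a finitely generated projective module. Over a B\'ezout domain, such a module is free.\qed

\begin{rem}
\textup{In particular, a plane fibration over a Dedekind $\Q$-scheme is automatically affine over its base. So, for separated morphisms, the affineness condition can be removed from the result of \cite{DMO} recalled in the introduction.}
\end{rem}

\section{Local triviality after blowing up}

We pass from valuation rings to a general base by Zariski's compactness argument. To keep control of the center we need the local rings of a relative Riemann--Zariski space. Their description is known (see \cite{Te}), and we include the proof in the case that we use.

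\begin{thm}\label{thmblow}
Let $S$ be an integral noetherian $\Q$-scheme and $X$ a plane fibration over $S$. Let $U$ be the largest open subset of $S$ over which $X$ is locally trivial. Then $U$ is not empty, and there exists a blowing up $S'\to S$, with center disjoint from $U$, such that $X_{S'}$ is locally trivial. If $S$ is normal, $S\setminus U$ has codimension at least $2$.
\end{thm}
\pf By finite presentation, $s\in U$ if and only if $X$ is trivial over $\OO_{S,s}$. So $U$ contains the generic point. If $S$ is normal, it contains the points of codimension $1$ by Theorem \ref{thmval}.

Call \textit{admissible} a coherent ideal $I$ of $\OO_S$ such that $I\vert_U=\OO_U$, and write $S_I$ for its blowing up. As $S_{II'}$ dominates $S_I$ and $S_{I'}$, these schemes form a cofiltered system. Let $Z_I\subset S_I$ be the closed set of points having no neighbourhood over which the pull-back of $X$ is trivial. The transition maps send these sets into one another.

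Suppose that no $Z_I$ is empty. They are compact Hausdorff spaces for the constructible topology, so there is a compatible family of points $s_I\in Z_I$. Let $s\in S\setminus U$ be their image and $\Spec A$ an affine neighbourhood of $s$. Consider, inside the function field of $S$, the local domain
\[R=\bigcup_I\OO_{S_I,s_I}.\]
We will show that $X_R$ is trivial. By finite presentation, $X$ will then be trivial over some $\OO_{S_I,s_I}$, which contradicts $s_I\in Z_I$.

An ideal of $A$ whose zero set does not meet $U$ extends to an admissible ideal, by taking the schematic closure. It therefore generates a principal ideal of $R$. In particular, if $I_0\subset A$ is the ideal of the complement of $U$, then $I_0R=tR$ for some $t\in I_0$. The element $t$ is not zero, and it is not a unit of $R$ because $s\notin U$.

We claim that every ideal $(h_1,\dots,h_r,t^n)$ of $R$ is principal. The $h_i$ belong to one of the rings $\OO_{S_I,s_I}$. This ring is a localization of $A[I/g]$ for some $g\in I$, where we still write $I$ for the corresponding ideal of $A$, and we have $IR=gR$. Up to units of $R$, we can thus write $h_i=a_i/g^m$ with $a_i\in A$. Then
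\[g^m(h_1,\dots,h_r,t^n)R=\left((a_1,\dots,a_r)+I^mI_0^n\right)R,\]
and the right hand side is principal by the previous paragraph. This proves the claim. As $R$ is local, the ideal is generated by one of $h_1,\dots,h_r,t^n$.

Put $\p=\bigcap_nt^nR$. If $h\notin\p$, then $t^n$ does not divide $h$ for some $n$, so $h$ divides $t^n$ by the claim. Conversely, a divisor of a power of $t$ is not in $\p$, since $t$ is not a unit. It follows that $\p$ is prime, that $R_\p=R[1/t]$ and that $\p R_\p=\p$. For $h,h'\notin\p$, the ideal $(h,h')$ contains a power of $t$, so it is principal. Hence $R/\p$ is a valuation ring.

The morphism $\Spec R_\p\to S$ factors through $U$, and $R_\p$ is local, so $X$ is trivial over $R_\p$. It is trivial over $R/\p$ by Theorem \ref{thmval}. By Lemma \ref{glue}, $X_R$ is trivial.\qed

\begin{coro}
Let $X$ be a plane fibration over a noetherian $\Q$-scheme $S$. There exists a proper morphism $S'\to S$ such that every point of $S$ has a preimage with the same residue field and $X_{S'}$ is locally trivial. In particular, $X$ is locally trivial for the cdh topology.
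\end{coro}
\pf Apply Theorem \ref{thmblow} to the irreducible components of $S$, with their reduced structure. The union of the centers is a proper closed subset of $S$, for which the statement holds by noetherian induction. Take for $S'$ the disjoint union of the schemes so obtained.\qed

\begin{ex}
\textup{The following example (see \cite{Wi} and \cite{DMO}, Section 2) shows that the blowing up is needed in Theorem \ref{thmblow}, even when $S$ is smooth. Let $S=\Spec\Q[a,b]$ and
\[X=\{av-bu=z(1-z)\}\setminus\{a=b=0,\ z=1\}\subset S\times\A^3.\]
This is a plane fibration over $S$. Over any affine neighbourhood of the origin, it is the complement of a non-empty closed set of codimension $2$ in a smooth affine variety. So it is not affine there, and it is not locally trivial.}

\textup{Blow up the origin, and consider the chart $b=at$. The function
\[r=\frac za=\frac{v-tu}{1-z}\]
is regular on the pull-back of $X$. We have $z=ar$ and $v=tu+r(1-ar)$, so $(u,r)$ is a coordinate system over this chart. The other chart is symmetric.}
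\end{ex}

\end{document}
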